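\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\Large\bf Lie Groups without Exponential Function,\\[2mm]
{\boldmath $k_\omega$}-Groups and Diffeomorphisms of the Line}
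\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.}
We construct Lie groups which are modelled on complete locally convex spaces but have no exponential function, and hence are not regular in Milnor's sense. A Fr\'echet example is the group of increasing diffeomorphisms of~$\R$ in the compact-open $C^\infty$-topology. Among $k_\omega$-groups, we find polynomial group laws on~$\R^\infty$ without exponential function, and a Lie group diffeomorphic to~$\R^\infty$ which is free as an abstract group. The latter has no non-trivial one-parameter subgroups. It shows that simply connected Lie groups are not determined by their Lie algebras, and that continuous homomorphisms between Lie groups need not be smooth. Complex Kac-Moody groups are topological quotients of it.%
{\renewcommand{\thefootnote}{}\footnotetext{{\em Classification\/}: 22E65 (main); 22A05, 20E06, 54D50, 58D05.\\
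{\em Keywords\/}: Regular Lie group, exponential function, $k_\omega$-group, direct limit, final group topology, diffeomorphism group, automatic smoothness, Kac-Moody group.}}

\section*{Introduction}
The union of an ascending sequence of connected finite-dimensional Lie groups of unbounded dimension is a Lie group modelled on the space $\R^\infty$ of finite sequences, and the usual Lie theory applies to it~\cite{Gl2}. Gl\"ockner, Gramlich and Hartnick~\cite{GGH} studied such unions within the class of \emph{$k_\omega$-groups}, the Hausdorff groups which are direct limits of sequences of compact subspaces. This class also contains groups of another kind, such as Kac-Moody groups, polynomial loop groups and free topological groups over compact spaces. Their compact pieces are singular, and they have few one-parameter subgroups or none. Can a group of this kind be a Lie group?

This leads to the basic problems of Lie theory on locally convex spaces, which go back to Milnor~\cite{Mil} and are collected in~\cite[Section~II]{Nee} (see also \cite{Gl3}, \cite{Gl4}). For Lie groups modelled on \emph{complete} locally convex spaces, they read:
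\begin{itemize}
\item[(Q1)] Is every such group regular? Does it at least have an exponential function?
\item[(Q2)] Are two connected, simply connected groups with isomorphic Lie algebras isomorphic?
\item[(Q3)] Is every continuous homomorphism smooth?
\item[(Q4)] Is every such group complete in its left uniform structure?
\end{itemize}
We answer all four questions in the negative.

Several partial results are known. Milnor settled (Q2) for regular groups~\cite{Mil}. H\"older continuous homomorphisms are smooth~\cite{Gl3}, and the principal classes of examples are complete~\cite{Gl4}. Lie groups without exponential function exist on \emph{incomplete} model spaces~\cite{Gl1}. We know of no earlier counterexample to (Q1) modelled on a Fr\'echet space or on~$\R^\infty$, and of no earlier answer to (Q2)--(Q4).

Each of our groups sits in a vector space as a subset which is not open, although its tangent space at the identity is the whole vector space. The task is to find a chart nevertheless. Section~\ref{secdiff}, on the metrizable case, can be read independently of the later sections.

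\medskip\noindent
{\bf A Fr\'echet example.}
Theorem~\ref{thmdiff} shows that $\Diff_+(\R)$, with the compact-open $C^\infty$-topology, is a Fr\'echet-Lie group whose Lie algebra consists of \emph{all} smooth vector fields on~$\R$. Incomplete vector fields have no exponential, and the group is not complete. This answers (Q1) and (Q4). Magnot~\cite{Mag} had observed the failure of regularity for such groups as diffeological groups; what we add is the manifold structure. Charts obtained by solving a differential equation were used before for mapping groups on~$\R$ (see \cite[\S38]{KM} and~\cite{NW}).

\medskip\noindent
{\bf Polynomial group laws.}
In Sections~\ref{secunits} and~\ref{secpoly}, we enlarge an arbitrary associative algebra of countable dimension to an algebra whose unit group~$G$ is isomorphic to infinite-dimensional affine space. Thus $G$ is a Lie group and a $k_\omega$-group, and it has no exponential function (Theorem~\ref{thmpoly}). Polynomial loop groups embed in such groups as closed subgroups. By contrast, the loop Grassmannian is not locally a union of smooth analytic spaces~\cite{FGT}. We use the Whitehead lemma and the Eilenberg swindle as in algebraic $K$-theory (cf.~\cite{Wag}). Storing the error of a retraction in an extra linear factor is a device familiar from infinite-dimensional topology (cf.\ \cite{Tor}, \cite{Sak}).

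\medskip\noindent
{\bf A free Lie group.}
In Section~\ref{secfree}, we construct a Lie group~$H$, diffeomorphic to~$\R^\infty$, which has the same Lie algebra as~$G$ and is free as an abstract group (Theorem~\ref{thmfree}). No non-zero element of its Lie algebra has an exponential, and (Q2) fails. Suitable free topological groups were known to be \emph{topological} manifolds modelled on~$\R^\infty$~\cite{Zar}.

\medskip\noindent
{\bf Final group topologies and Kac-Moody groups.}
Section~\ref{sechom} shows that continuous curves in arbitrary topological groups extend to continuous homomorphisms on~$H$ (Theorem~\ref{thmext}). Hence (Q3) fails, and a topological group can carry different Lie group structures. It also follows that the complex Kac-Moody groups and unitary forms of~\cite{GGH} are topological quotients of~$H$.

\section{Notation and terminology}\label{secnot}
Throughout, $\K$ is $\R$ or~$\C$. Smoothness always refers to the underlying real spaces.

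\medskip\noindent
{\bf Lie groups.}
As in~\cite{Mil}, a map $f\colon U\to F$ on an open subset of a locally convex space~$E$ is \emph{smooth} if it is continuous and its iterated directional derivatives exist and are continuous as maps $U\times E^k\to F$. A \emph{Lie group} is a group with a manifold structure, modelled on a Hausdorff locally convex space, for which the group operations are smooth. We write $L(G)$ for its Lie algebra. An element $x\in L(G)$ \emph{has an exponential} if $x=\gamma'(0)$ for a smooth homomorphism $\gamma\colon\R\to G$. If every $x$ does, then $G$ \emph{has an exponential function}. Regularity requires that every smooth curve in $L(G)$ be the logarithmic derivative of a curve in~$G$. Applied to constant curves, this shows that regular Lie groups have an exponential function.

We use two standard facts (see \cite[Chapter~I]{KM} and \cite[\S12]{BGN}):
\begin{itemize}
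\item[(F1)] A map between real Fr\'echet spaces is smooth if and only if it takes smooth curves to smooth curves.
\item[(F2)] A curve $t\mapsto u_t$ in the Fr\'echet space $C^\infty(\R)$ is smooth if and only if $(t,x)\mapsto u_t(x)$ is smooth.
\end{itemize}

\noindent
{\bf Spaces of countable dimension.}
A vector space of at most countable dimension, such as $\K^\infty=\bigcup_n\K^n$, is given its finest locally convex topology. It is then complete, its vector subspaces are closed, and linear maps on it are continuous. This topology is the direct limit topology of the finite-dimensional subspaces, the same holds for finite products, and each compact set spans a finite-dimensional subspace \cite[Propositions 8.13 and~4.7, Lemma~1.1]{GGH}.

\begin{la}\label{smoothtest}
A map from $\K^\infty$ to a locally convex space is smooth if and only if its restriction to each $\K^n$ is smooth.
\end{la}
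\begin{proof}
Suppose the restrictions are smooth. Finitely many vectors lie in a common~$\K^n$, so all iterated directional derivatives exist. The $k$th one is continuous on each $(\K^n)^{k+1}$, and hence on the direct limit $(\K^\infty)^{k+1}$. The converse is clear.
\end{proof}

\begin{la}\label{chart}
Let $E_n$ be $\K$-vector spaces of finite dimensions $d_n\to\infty$, and let $\phi_n\colon E_n\to M$ be injective maps whose images cover a set~$M$. Suppose that $\phi_n=\phi_{n+1}\circ j_n$ for smooth maps $j_n\colon E_n\to E_{n+1}$ which have linear left inverses. Then there are diffeomorphisms $\theta_n\colon\K^{d_n}\to E_n$ and a bijection $\theta\colon\K^\infty\to M$ with $\theta|_{\K^{d_n}}=\phi_n\circ\theta_n$. If all $j_n$ are polynomial, then all $\theta_n$ and $\theta_n^{-1}$ can be chosen polynomial.
\end{la}
\begin{proof}
Let $\theta_1$ be a linear isomorphism. Given $\theta_n$, choose a linear left inverse $\ell$ of~$j_n$ and a linear isomorphism $\iota\colon\K^{d_{n+1}-d_n}\to\ker\ell$. Put
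\[
\theta_{n+1}(x,y):=j_n(\theta_n(x))+\iota(y).
\]
The inverse is $v\mapsto(\theta_n^{-1}(\ell v),\iota^{-1}(v-j_n(\ell v)))$. Since $\phi_{n+1}\circ\theta_{n+1}$ extends $\phi_n\circ\theta_n$, these maps combine to a bijection~$\theta$.
\end{proof}

In this situation, we make $M$ a manifold with the global chart~$\theta^{-1}$. Then $M$ is a $k_\omega$-space whose topology is final with respect to the~$\phi_n$. Each $\phi_n$ is smooth, and each tangent vector of~$M$ lies in the image of some $T\phi_n$. By Lemma~\ref{smoothtest}, a map on $M$ (resp., $M\times M$) with values in a locally convex space is smooth if its compositions with all $\phi_n$ (resp., $\phi_n\times\phi_n$) are smooth.

\section{The diffeomorphism group of the line}\label{secdiff}
Let $\Diff_+(\R)$ be the group of increasing smooth diffeomorphisms of~$\R$. The obstacle to finding a chart is that surjectivity is a condition at infinity. We remove it by parametrizing the graph of a diffeomorphism by a quantity which becomes large only if \emph{both} coordinates do. Put
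\[
m(x,y):=\log\Big(1+\frac{1}{e^{-x}+e^{-y}}\Big),\qquad
h(x,y):=m(x,y)-m(-x,-y).
\]

\begin{la}\label{hlemma}
\begin{itemize}
\item[\rm(a)] The partial derivatives $h_x$ and $h_y$ are positive, and $h(0,0)=0$.
\item[\rm(b)] We have $h(x_n,y_n)\to+\infty$ if and only if both $x_n\to+\infty$ and $y_n\to+\infty$. The same holds with $-\infty$ in place of $+\infty$.
\item[\rm(c)] The map $\Xi(x,y):=(h(x,y),\,y-x)$ is a diffeomorphism of~$\R^2$.
\end{itemize}
\end{la}
\begin{proof}
Part (a) holds because $m$ has positive partial derivatives. With $\mu:=\min\{x,y\}$, we have
\[
0<\log(1+e^\mu/2)\leq m(x,y)\leq\log(1+e^\mu).
\]
If $h\to+\infty$, then $m(x,y)\to+\infty$ and thus $\mu\to+\infty$. If $\mu\to+\infty$, then $m(x,y)\to+\infty$ and $m(-x,-y)\to0$. As $h$ is odd, (b) follows. By (a) and~(b), the function $x\mapsto h(x,x+\sigma)$ is bijective for each~$\sigma$. So $\Xi$ is bijective, and its Jacobian is $h_x+h_y>0$.
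\end{proof}

We write $(\tau,\sigma)=\Xi(x,y)$, and regard $a:=h_x$ and $b:=h_y$ as positive smooth functions of $(\tau,\sigma)$. Call $\phi\in C^\infty(\R)$ \emph{admissible} if
\[
-\frac1{a(\tau,\phi(\tau))}\;<\;\phi'(\tau)\;<\;\frac1{b(\tau,\phi(\tau))}\qquad\mbox{for all $\tau\in\R$.}
\]
A family of functions indexed by $t\in\R$ is called \emph{smooth} if it is jointly smooth in $t$ and the argument. If a smooth family consists of diffeomorphisms of~$\R$, then the inverses form a smooth family, by the inverse function theorem in~$\R^2$.

\begin{la}\label{graphs}
For $f\in\Diff_+(\R)$, the image under $\Xi$ of the graph of~$f$ is the graph of an admissible function~$\phi_f$. The map $f\mapsto\phi_f$ is a bijection onto the set of admissible functions. This map and its inverse preserve smooth families.
\end{la}
\begin{proof}
For $\phi\in C^\infty(\R)$, put $(x(\tau),y(\tau)):=\Xi^{-1}(\tau,\phi(\tau))$. Then $ax'+by'=1$ and $y'-x'=\phi'$, so that
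\[
x'=\frac{1-b\phi'}{a+b},\qquad y'=\frac{1+a\phi'}{a+b}.
\]
Thus $\phi$ is admissible if and only if $x'>0$ and $y'>0$. In this case, $x$ and $y$ are diffeomorphisms of~$\R$ by Lemma~\ref{hlemma}\,(b), and the curve $(x,y)$ is the graph of $f=y\circ x^{-1}$.

Conversely, let $f\in\Diff_+(\R)$. By Lemma~\ref{hlemma}, $T_f(x):=h(x,f(x))$ is an increasing diffeomorphism of~$\R$. So $\Xi$ takes the graph of~$f$ to that of
\begin{equation}\label{phif}
\phi_f=(f-\id)\circ T_f^{-1},
\end{equation}
which is admissible by the above. Both formulas preserve smooth families.
\end{proof}

For $-1/a<p<1/b$, define
\[
U(\tau,\sigma,p):=\frac{p}{1+ap}+\frac{p}{1-bp}.
\]

\begin{la}\label{ode}
The map $\phi\mapsto\big(\phi(0),\,U(\cdot,\phi,\phi')\big)$ is a bijection from the set of admissible functions onto $E:=\R\times C^\infty(\R)$. A family of admissible functions is smooth if and only if its image is a smooth curve in~$E$.
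\end{la}
\begin{proof}
We have $\partial_pU=(1+ap)^{-2}+(1-bp)^{-2}>0$, and $U$ tends to $-\infty$ and $+\infty$ at the two ends of the interval. Hence $u=U(\tau,\sigma,p)$ has a unique solution $p=\Phi(\tau,\sigma,u)$, and $\Phi$ is smooth on~$\R^3$. Both summands of~$U$ have the sign of~$p$, and one of them has modulus at least~$|p|$. Therefore $|\Phi(\tau,\sigma,u)|\leq|u|$.

The preimages of $(c,u)\in E$ are the solutions on~$\R$ of
\[
\phi'(\tau)=\Phi(\tau,\phi(\tau),u(\tau)),\qquad\phi(0)=c.
\]
The maximal solution satisfies $|\phi'|\leq|u|$, so it cannot escape in finite time. It is therefore defined on all of~$\R$, and it is admissible. The last assertion follows from (F2) and the smooth dependence of solutions on parameters.
\end{proof}

\begin{thm}\label{thmdiff}
The group $\Diff_+(\R)$, with the compact-open $C^\infty$-topology, is a Lie group diffeomorphic to the Fr\'echet space $\R\times C^\infty(\R)$. Its smooth curves are the smooth families of diffeomorphisms. Its Lie algebra consists of all smooth vector fields on~$\R$, with the negative of the usual bracket. This Lie group has no exponential function, and it is not complete in its left uniform structure.
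\end{thm}
\begin{proof}
Composing the bijections of Lemmas~\ref{graphs} and~\ref{ode}, we obtain a bijection $\kappa\colon\Diff_+(\R)\to E$ under which smooth families correspond exactly to smooth curves. We use $\kappa$ as a global chart. Products and inverses of smooth families are smooth families. By (F1), the group operations are smooth.

\emph{The topology.}
By (F1) and (F2), the map $\kappa^{-1}\colon E\to C^\infty(\R)$ is smooth and hence continuous. Conversely, let $f_n\to f$ in $C^\infty(\R)$, where $f_n,f\in\Diff_+(\R)$. Then $T_{f_n}\to T_f$. Given a compact interval~$J$, choose a compact interval~$I$ such that $J$ lies in the interior of $T_f(I)$. Then $J\sub T_{f_n}(I)$ for large~$n$, and $T_{f_n}^{-1}\to T_f^{-1}$ uniformly on~$J$ with all derivatives. By~(\ref{phif}), $\phi_{f_n}\to\phi_f$ in $C^\infty(\R)$, whence $\kappa(f_n)\to\kappa(f)$.

\emph{The Lie algebra.}
Let $(f_t)$ be a smooth family with $f_0=\id$, and put $\xi:=\partial_tf_t|_{t=0}$ and $T:=T_{\id}$. Differentiating~(\ref{phif}) gives $\partial_t\phi_{f_t}|_{t=0}=\xi\circ T^{-1}$. Since $\phi_{\id}=0$, $T(0)=0$ and $U=2p+O(p^2)$, we obtain
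\[
\partial_t\kappa(f_t)|_{t=0}=\big(\xi(0),\,2(\xi\circ T^{-1})'\big).
\]
As a function of~$\xi$, the right hand side is an isomorphism $C^\infty(\R)\to E$ of Fr\'echet spaces. So the tangent space at $\id$ is the space of all smooth vector fields, and the velocity of $(f_t)$ is~$\xi$. The adjoint action is $\Ad(f)\xi=(f'\xi)\circ f^{-1}$, and differentiation gives $[\zeta,\xi]=\zeta'\xi-\zeta\xi'$.

\emph{The exponential function.}
If $\gamma$ is a smooth one-parameter group with $\gamma'(0)=\xi$, then $t\mapsto\gamma(t)(0)$ solves $\dot x=\xi(x)$ on all of~$\R$. This is impossible for $\xi(x)=1+x^2$.

\emph{Completeness.}
Choose $f_n\in\Diff_+(\R)$ with $f_n=\arctan$ on $[-n,n]$. For $k,l\geq n$, the map $f_k^{-1}\circ f_l$ is the identity on $[-n,n]$. So $(f_n)$ is a left Cauchy sequence. Its pointwise limit is not surjective, so it has no limit in the group.
\end{proof}

\section{Unit groups and their finite-dimensional pieces}\label{secunits}
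From now on, an \emph{algebra} is an associative $\K$-algebra of at most countable dimension, not necessarily unital. We write $R^+=\K1\oplus R$ for the algebra obtained by adjoining a unit to~$R$, and $G(R)$ for the group of invertible elements in $1+R$. If $R$ is unital, then $G(R)$ is isomorphic to its unit group. The injection
\[
\eta\colon G(R)\to R\times R,\qquad\eta(g):=(g-1,\,g^{-1}-1)
\]
has closed image, and we give $G(R)$ the induced topology. A map $f$ from a finite-dimensional space to $G(R)$ is called \emph{polynomial} if $\eta\circ f$ is a polynomial map into a finite-dimensional subspace. Pointwise products and inverses of polynomial maps are polynomial.

The intersection of $\eta(G(R))$ with a finite-dimensional subspace is an algebraic set, in general a singular one. We enlarge $R$ so that each such set lies in an affine space inside the group. This takes two operations on algebras.

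\medskip\noindent
{\bf The swindle.}
Let $E_{kl}$ ($k,l\geq0$) be the standard infinite matrix units. For $i,j\in\{0,1\}$, put
\[
P_{ij}:=\sum_{k\geq0}E_{2k+i,\,2k+j},\qquad Q_{ij}:=\sum_{k\geq0}E_{2k+1+i,\,2k+1+j}.
\]
Let $\cT$ be the algebra generated by these eight matrices. It contains the idempotent $E_{00}=P_{00}+P_{11}-Q_{00}-Q_{11}$. We identify $R$ with the subalgebra $R\otimes E_{00}$ of $R\otimes\cT$, and regard the elements of $(R\otimes\cT)^+$ as infinite matrices over~$R^+$.

\begin{la}\label{swindle}
There is a map $\Psi\colon R\times R\to G(R\otimes\cT)$, polynomial on each finite-dimensional subspace, such that
\[
\Psi(\eta(g))=g\quad(g\in G(R)),\qquad\Psi(sx,-sx)=1+sx+O(s^2)\quad(x\in R).
\]
\end{la}
\begin{proof}
For $a,b\in R$, put $A:=1+a$, $B:=1+b$ and
\[
M:=\begin{pmatrix}1&A\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-B&1\end{pmatrix}
\begin{pmatrix}1&A\\0&1\end{pmatrix}
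\begin{pmatrix}0&-1\\1&0\end{pmatrix}
=\begin{pmatrix}2A-ABA&AB-1\\1-BA&B\end{pmatrix}.
\]
The matrix $M$ is invertible and congruent to~$1$ modulo~$R$. Thus $M\in G(M_2(R))$, and both $M$ and $M^{-1}$ are polynomial in $(a,b)$.

The $P_{ij}$ multiply like $2\times2$ matrix units, and so do the~$Q_{ij}$. They therefore define homomorphisms $P,Q\colon M_2(R)\to R\otimes\cT$, which we extend unitally. Put $\Psi(a,b):=P(M)\,Q(M)$. If $AB=BA=1$, then $M=\diag(A,B)$ and
\[
\Psi(a,b)=\diag(A,B,A,B,\ldots)\,\diag(1,A,B,A,\ldots)=\diag(A,1,1,\ldots).
\]
This is the first formula. For $(a,b)=(sx,-sx)$, we have $AB=BA=1-s^2x^2$. The same calculation, carried out modulo~$s^2$, gives the second.
\end{proof}

\noindent
{\bf Free products.}
Let $S$ be an algebra, and let $V$ be a copy of~$\K^\infty$ with zero multiplication. Their coproduct $S*V$ is the direct sum of all non-empty alternating tensor products
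\[
S,\quad V,\quad S\otimes V,\quad V\otimes S,\quad S\otimes V\otimes S,\quad\ldots
\]
One multiplies by concatenation, multiplying the two adjacent factors if they come from the same algebra. The projections $\rho\colon S*V\to S$ and $\lambda\colon S*V\to V$ are algebra homomorphisms, and we extend $\rho$ unitally. The group $G(V)=1+V$ is isomorphic to the additive group of~$V$.

\begin{la}\label{freeprod}
The subgroups $G(S)$ and $1+V$ of $G(S*V)$ generate their free product.
\end{la}
\begin{proof}
Let $z_1,\ldots,z_k$ be non-zero elements taken alternately from $S$ and~$V$. The component of tensor length~$k$ in $(1+z_1)\cdots(1+z_k)$ is $z_1\otimes\cdots\otimes z_k\neq0$.
\end{proof}

Starting from any algebra~$R_0$, we define
\begin{equation}\label{tower}
S_n:=R_n\otimes\cT,\qquad R_{n+1}:=S_n*V_n,\qquad R:=\bigcup_{n\geq0}R_n,
\end{equation}
where each $V_n$ is a new copy of~$V$. For the rest of the article, $R$ denotes this algebra and $G:=G(R)$. The dimension of~$R$ is countably infinite.

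\begin{prop}\label{sheet}
For each finite-dimensional subspace $W\sub R\times R$, there are a polynomial map $\psi\colon W\to G$ and a linear map $\pi\colon R\times R\to W$ such that:
\begin{itemize}
\item[\rm(a)] $\psi(\eta(g))=g$ for all $g\in G$ with $\eta(g)\in W$;
\item[\rm(b)] $\pi\circ\eta\circ\psi=\id_W$;
\item[\rm(c)] $\psi(sx,-sx)=1+sx+O(s^2)$ whenever $(x,-x)\in W$.
\end{itemize}
\end{prop}
\begin{proof}
Choose $n$ with $W\sub R_n\times R_n$, and let $\Psi\colon W\to G(S_n)$ be the map from Lemma~\ref{swindle}. Choose a linear projection $p\colon S_n\times S_n\to W$, and a linear injection $\iota\colon W\to V_n$ with linear left inverse~$\iota'$. Put
\[
\delta(w):=w-p(\eta(\Psi(w))),\qquad\psi(w):=\Psi(w)\,\big(1+\iota(\delta(w))\big)\in G(R_{n+1}).
\]
If $w=\eta(g)$, then $g\in G(R_n)$, $\Psi(w)=g$ and $\delta(w)=0$. This proves~(a). Since $\eta(\Psi(sx,-sx))=(sx,-sx)+O(s^2)$, we have $\delta(sx,-sx)=O(s^2)$, and (c) follows. Finally, $\rho(\psi(w))=\Psi(w)$ and $\lambda(\psi(w)-1)=\iota(\delta(w))$. Hence (b) holds for any linear extension of the map
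\[
R_{n+1}\times R_{n+1}\to W,\qquad(a,b)\mapsto p(\rho(a),\rho(b))+\iota'(\lambda(a)).\qedhere
\]
\end{proof}

\section{Polynomial group laws on {\boldmath $\K^\infty$}}\label{secpoly}
An element of an algebra is \emph{algebraic} if its powers span a finite-dimensional subspace.

\begin{thm}\label{thmpoly}
Let $R_0$ be an algebra, and let $R$ be as in~{\rm(\ref{tower})}.
\begin{itemize}
\item[\rm(a)] There is a homeomorphism $\theta\colon\K^\infty\to G=G(R)$ which turns multiplication and inversion into maps that are polynomial on each finite-dimensional subspace. Thus $G$ is a $k_\omega$-group and a Lie group modelled on~$\K^\infty$. It contains $G(R_0)$ as a closed topological subgroup.
\item[\rm(b)] The differential at~$1$ of $g\mapsto g-1$ identifies $L(G)$ with~$R$, equipped with the commutator bracket.
\item[\rm(c)] An element $x\in R$ has an exponential if and only if it is algebraic. The Lie group $G$ has no exponential function.
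\end{itemize}
\end{thm}
\begin{proof}
(a) Choose recursively finite-dimensional subspaces $W_1\sub W_2\sub\cdots$ with union $R\times R$, and maps $\psi_n,\pi_n$ as in Proposition~\ref{sheet}, such that $\eta(\psi_n(W_n))\sub W_{n+1}$. The polynomial map $j_n:=\eta\circ\psi_n\colon W_n\to W_{n+1}$ has the linear left inverse $\pi_n|_{W_{n+1}}$. By Proposition~\ref{sheet}\,(a), $\psi_{n+1}\circ j_n=\psi_n$ and the images of the~$\psi_n$ cover~$G$. Lemma~\ref{chart} provides $\theta$ and polynomial isomorphisms~$\theta_n$, and we have
\begin{equation}\label{coord}
\theta^{-1}(g)=\theta_n^{-1}(\eta(g))\qquad\mbox{whenever $\eta(g)\in W_n$.}
\end{equation}
The restriction of $\theta$ to each finite-dimensional subspace is polynomial. Hence $\theta$ is continuous and $\eta\circ\theta$ is smooth. As a closed subset of $R\times R$, the set $\eta(G)$ is the direct limit of the sets $\eta(G)\cap W_n$. So $\theta^{-1}$ is continuous, by~(\ref{coord}).

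Formula~(\ref{coord}) also shows the following. Let $f$ be a map from a finite-dimensional space to~$G$ such that $\eta\circ f$ is a polynomial (resp., smooth) map into some~$W_n$. Then $\theta^{-1}\circ f$ is polynomial (resp., smooth). Applying this to $(u,v)\mapsto\theta(u)\theta(v)$ and $u\mapsto\theta(u)^{-1}$ on finite-dimensional subspaces, we see that the group operations are polynomial there. By Lemma~\ref{smoothtest}, they are smooth. The assertion on $G(R_0)$ holds because $R_0\times R_0$ is a closed topological vector subspace of $R\times R$.

(b) Let $D\colon T_1G\to R$ be the differential in question. The differential of~$\eta$ at~$1$ is $v\mapsto(Dv,-Dv)$. It is injective, because each $v$ is tangent to some~$\psi_n$ and $\pi_n\circ\eta\circ\psi_n=\id$. So $D$ is injective. It is surjective by Proposition~\ref{sheet}\,(c), and hence an isomorphism of locally convex spaces. Differentiating conjugation gives $\Ad(g)x=gxg^{-1}$, and differentiating again gives $[y,x]=yx-xy$.

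(c) If $x$ is algebraic, then the exponential series $e^{tx}$ converges in the finite-dimensional algebra generated by $1$ and~$x$, and defines a smooth one-parameter group in~$G$. Conversely, let $\gamma\colon\R\to G$ be a smooth homomorphism with $\gamma'(0)=x$. Then $\gamma'(t)=\gamma(t)x$, so $\gamma^{(k)}(0)=x^k$ for all~$k$. The compact set $\gamma([-1,1])$ spans a finite-dimensional subspace of~$R^+$, which contains all these derivatives. Hence $x$ is algebraic. For non-zero $s\in S_1$ and $v\in V_1$, the powers of $s\otimes v\in R_2$ are non-zero and have different tensor lengths. This element therefore has no exponential.
\end{proof}

For $\K=\C$, the group operations are holomorphic, so that $G$ is a complex Lie group.

\begin{cor}
Every Lie algebra of at most countable dimension embeds in the Lie algebra of a Lie group modelled on~$\K^\infty$. The loop group $\SL_n(\C[t,t^{-1}])$, with its direct limit topology, is a closed subgroup of a complex Lie group modelled on~$\C^\infty$.
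\end{cor}
\begin{proof}
Take for $R_0$ the universal enveloping algebra, resp., $M_n(\C[t,t^{-1}])$.
\end{proof}

\section{A Lie group which is a free group}\label{secfree}
Now let $\K=\R$. The maps of Proposition~\ref{sheet} may be changed freely away from the part of the group that has to be covered. We use this freedom to avoid all group relations.

\begin{thm}\label{thmfree}
There is a subgroup $H\leq G$, with a Lie group structure making it diffeomorphic to~$\R^\infty$, such that:
\begin{itemize}
\item[\rm(a)] the inclusion $H\to G$ is smooth and induces an isomorphism $L(H)\to L(G)$ of topological Lie algebras;
\item[\rm(b)] $H$ is free as an abstract group.
\end{itemize}
\end{thm}

\noindent
{\bf The construction.}
Fix a basis $b_1,b_2,\ldots$ of $R\times R$ and a norm on this space; the norm serves only to define balls. We recursively construct:
\begin{itemize}
\item finite-dimensional subspaces $W_0\sub W_1\sub\cdots$ of $R\times R$, and closed balls $D_n\sub W_n$ centred at~$0$;
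\item maps $\phi_n\colon W_n\to G$ with $\phi_n(0)=1$, such that $\eta\circ\phi_n$ is a smooth map into a finite-dimensional subspace;
\item linear maps $\pi_n\colon R\times R\to W_n$ with $\pi_n\circ\eta\circ\phi_n=\id$.
\end{itemize}
We start with $W_0=D_0=\{0\}$. Given the data for~$n$, put
\[
Y_n:=\phi_n(W_n),\qquad Z_n:=\phi_n(D_n),\qquad C_n:=Y_n\cup Z_nZ_n^{-1},\qquad X_{n+1}:=\eta(C_n).
\]
Let $W_{n+1}$ be the span of $W_n$, $X_{n+1}$ and $b_{n+1}$. It is finite-dimensional; note that $X_1=\{0\}$ and $W_1=\R b_1$. The set $X_{n+1}$ contains~$0$ and is closed in $W_{n+1}$. Indeed, $Z_nZ_n^{-1}$ is compact, and $\eta(Y_n)$ is the solution set of $w=\eta(\phi_n(\pi_nw))$.

Let $\psi$ and $\pi$ be the maps of Proposition~\ref{sheet} for $W_{n+1}$. Choose $m\geq1$ with $\psi(W_{n+1})\sub G(S_m)$, an element $a\in G(S_m)\setminus\{1\}$, and a linear injection $\iota\colon\R\times W_{n+1}\to V_m$. Choose also a smooth function $\beta\geq0$ on $W_{n+1}$ whose zero set is exactly $X_{n+1}$. Define
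\begin{equation}\label{defphi}
\nu(w):=1+\beta(w)\,\iota(1,w),\qquad
\phi_{n+1}(w):=\psi(w)\,\nu(w)\,a\,\nu(w)\,a^{-1}.
\end{equation}
The projection $\rho\colon R_{m+1}\to S_m$ satisfies $\rho\circ\phi_{n+1}=\psi$. So we can take for $\pi_{n+1}$ any linear extension of $\pi\circ(\rho\times\rho)$.

On $X_{n+1}$, we have $\phi_{n+1}=\psi$. By Proposition~\ref{sheet}\,(a),
\begin{equation}\label{keep}
\phi_{n+1}(\eta(g))=g\qquad\mbox{for all $g\in C_n$.}
\end{equation}
In particular, $Y_n\sub C_n\sub Y_{n+1}$. Finally, choose the ball $D_{n+1}$ so large that it contains $\eta(\phi_k(w))$ for all $k\leq n$ and all $w\in W_k$ with $\|w\|\leq n$. By~(\ref{keep}), this ensures:
\begin{equation}\label{absorb}
\mbox{if $B\sub W_k$ is bounded, then $\phi_k(B)\sub Z_n$ for all large $n$.}
\end{equation}
We put $H:=\bigcup_nY_n$ and $H_n:=\langle Y_n\rangle$.

\begin{la}\label{freestep}
The group $H_{n+1}$ is the free product of $H_n$ and a free group with basis $\phi_{n+1}(W_{n+1}\setminus X_{n+1})$.
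\end{la}
\begin{proof}
Write $\phi:=\phi_{n+1}$. As $Y_n\sub\phi(X_{n+1})=C_n\sub H_n$, the group $H_{n+1}$ is generated by $H_n$ and the proposed basis. Moreover, $H_n\sub G(S_m)$, since $Y_n\sub\psi(W_{n+1})$. Consider a product
\[
g=h_0\,\phi(w_1)^{\ve_1}\,h_1\cdots\phi(w_k)^{\ve_k}\,h_k
\]
with $k\geq1$, $h_i\in H_n$, $w_i\notin X_{n+1}$ and $\ve_i=\pm1$. Call an index $1\leq i<k$ \emph{critical} if $w_i=w_{i+1}$ and $\ve_i=-\ve_{i+1}$, and assume that $h_i\neq1$ for every critical~$i$. We must show that $g\neq1$.

Put $t_i:=\nu(w_i)^{\ve_i}a^{\ve_i}\nu(w_i)^{\ve_i}$. By~(\ref{defphi}),
\[
g=g_0\,t_1\,g_1\cdots t_k\,g_k\qquad\mbox{with $g_i\in G(S_m)$.}
\]
If $i$ is critical, then $g_i$ equals $a^{-1}h_ia$ or $\psi(w_i)^{-1}h_i\psi(w_i)$, so $g_i\neq1$. If $1\leq i<k$ and $g_i=1$, then the last letter of~$t_i$ merges with the first letter of~$t_{i+1}$ to give
\[
1+\ve_i\beta(w_i)\,\iota(1,w_i)+\ve_{i+1}\beta(w_{i+1})\,\iota(1,w_{i+1}).
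\]
Since $\beta(w_i),\beta(w_{i+1})>0$, this element equals~$1$ only if $i$ is critical, which is not the case. After these mergers, and after deleting $g_0$ or $g_k$ if trivial, we have a non-empty reduced word in $G(S_m)*(1+V_m)$. By Lemma~\ref{freeprod}, $g\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfree}]
Any two elements $g,h\in H$ lie in a common~$Z_n$, by~(\ref{absorb}). Then $gh^{-1}\in C_n\sub H$. So $H$ is a group and $H=\bigcup_nH_n$. As $H_0=\{1\}$, Lemma~\ref{freestep} proves~(b).

The smooth maps $j_n:=\eta\circ\phi_n\colon W_n\to W_{n+1}$ have the linear left inverses $\pi_n|_{W_{n+1}}$, and $\phi_{n+1}\circ j_n=\phi_n$ by~(\ref{keep}). We give $H$ the manifold structure from Lemma~\ref{chart}; it is diffeomorphic to~$\R^\infty$. Let $B\sub W_k$ be bounded and open, and choose $n$ with $\phi_k(B)\sub Z_n$. For $w,w'\in B$, formula~(\ref{keep}) gives
\[
\phi_k(w)\phi_k(w')^{-1}=\phi_{n+1}\big(\eta(\phi_k(w)\phi_k(w')^{-1})\big).
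\]
The argument of $\phi_{n+1}$ is a smooth function $B\times B\to W_{n+1}$. Hence $(g,h)\mapsto gh^{-1}$ is smooth, and $H$ is a Lie group.

Each $\phi_n$ is smooth as a map to~$G$, by~(\ref{coord}). So the inclusion $H\to G$ is smooth. Its differential at~$1$ is injective, since each $v\in T_1H$ lies in the image of some $T_0\phi_n$ and $\pi_n\circ\eta\circ\phi_n=\id$. For surjectivity, let $x\in R$ and choose $n$ with $(x,-x)\in W_{n+1}$. The function $\beta$ in~(\ref{defphi}) has a minimum at~$0$, so both $\beta$ and its derivative vanish there. Proposition~\ref{sheet}\,(c) therefore gives
\[
\phi_{n+1}(sx,-sx)=1+sx+O(s^2).
\]
Thus $L(H)\to L(G)$ is bijective. Both spaces carry the finest locally convex topology, and (a) follows.
\end{proof}

\begin{cor}
Every homomorphism $\R\to H$ is trivial. The Lie groups $G$ and $H$ are both diffeomorphic to~$\R^\infty$ and have isomorphic Lie algebras, but they are not isomorphic, even as abstract groups.
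\end{cor}
\begin{proof}
A free group has no non-trivial divisible subgroup, whereas $G$ contains the real vector group $1+V_0$.
\end{proof}

\section{Continuous homomorphisms and Kac-Moody quotients}\label{sechom}
For a topological group~$\Gamma$, let $\cP$ be the group of continuous paths $[0,1]\to\Gamma$ starting at~$1$, with the compact-open topology. The formula $c_t(\gamma)(s):=\gamma(ts)$ defines a continuous map $[0,1]\times\cP\to\cP$, with $c_0(\gamma)=1$ and $c_1(\gamma)=\gamma$. The following lemma is proved by the method of Dugundji's extension theorem.

\begin{la}\label{extend}
Let $X\sub\R^d$ be closed and non-empty. Every continuous map $f\colon X\to\cP$ extends continuously to~$\R^d$.
\end{la}
\begin{proof}
Take a Whitney partition of unity $(t_i)_{i\in\N}$ on $\R^d\setminus X$ (see \cite[Chapter~VI]{Ste}). It is locally finite, and there are points $x_i\in X$ and constants $N,C$ with the following property. At each~$w$, at most $N$ of the $t_i(w)$ are non-zero, and $|w-x_i|\leq C\dist(w,X)$ for these indices. Put $T_i:=\sum_{j\geq i}t_j$ and
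\[
f(w):=\prod_{i\in\N}c_{T_i(w)}(f(x_i))\;c_{T_{i+1}(w)}(f(x_i))^{-1}\qquad(w\notin X),
\]
with the factors in increasing order. Factors with $t_i(w)=0$ are trivial, so $f$ is continuous on $\R^d\setminus X$.

Let $w\notin X$ tend to $x\in X$. Then
\[
f(w)=\prod_{j=1}^kc_{s_j}(g_j)\,c_{s_{j+1}}(g_j)^{-1}
\]
with $k\leq N$ and $1=s_1\geq\cdots\geq s_{k+1}=0$, where all the $g_j$ tend to $f(x)$. This expression is continuous in the $g_j$ and~$s_j$. It telescopes to $f(x)$ if all $g_j$ equal $f(x)$. Since the $s_j$ range over a compact set, $f(w)\to f(x)$.
\end{proof}

We identify $W_1$ with~$\R$, so that $\phi_1$ is a smooth curve in~$H$.

\begin{thm}\label{thmext}
Let $\Gamma$ be a topological group and $f\colon\R\to\Gamma$ a continuous map with $f(0)=1$. Then $f=\chi\circ\phi_1$ for a continuous homomorphism $\chi\colon H\to\Gamma$.
\end{thm}
\begin{proof}
Lift $f$ to the continuous map $\tilde f\colon\R\to\cP$ given by $\tilde f(w)(s):=f(sw)$. We construct compatible homomorphisms $\chi_n\colon H_n\to\cP$ such that $\chi_n\circ\phi_n$ is continuous. Since $H_1$ is free on $\phi_1(\R\setminus\{0\})$, there is $\chi_1$ with $\chi_1\circ\phi_1=\tilde f$.

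Given $\chi_n$, consider the map
\[
F\colon X_{n+1}\to\cP,\qquad F(\eta(g)):=\chi_n(g)\quad(g\in C_n).
\]
On the closed set $\eta(Y_n)$, it equals $\chi_n\circ\phi_n\circ\pi_n$ and is therefore continuous. The surjection
\[
D_n\times D_n\to\eta(Z_nZ_n^{-1}),\qquad(w,w')\mapsto\eta(\phi_n(w)\phi_n(w')^{-1})
\]
is a quotient map, because both spaces are compact Hausdorff. Its composition with~$F$ is $(w,w')\mapsto\chi_n(\phi_n(w))\,\chi_n(\phi_n(w'))^{-1}$, which is continuous. Thus $F$ is continuous on two closed sets which cover $X_{n+1}$. By Lemma~\ref{extend}, it extends to a continuous map $F\colon W_{n+1}\to\cP$. By Lemma~\ref{freestep} and~(\ref{keep}), $\chi_n$ extends to a homomorphism $\chi_{n+1}$ with $\chi_{n+1}\circ\phi_{n+1}=F$.

The resulting homomorphism $H\to\cP$ is continuous, as the topology of~$H$ is final with respect to the~$\phi_n$. Composing it with evaluation at $s=1$ gives~$\chi$.
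\end{proof}

\begin{cor}
There is a continuous homomorphism $\chi\colon H\to\R$ which is not smooth. The topological group $H\times\R$ carries two different Lie group structures modelled on~$\R^\infty$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thmext} to $f(t)=|t|$. The automorphism $(h,t)\mapsto(h,t+\chi(h))$ of the topological group $H\times\R$ is not smooth. It therefore transports the product structure to a different one.
\end{proof}

Recall from \cite[Definition~6.1 and Proposition~6.9]{GGH} that the Kac-Peterson topology on a complex Kac-Moody group $G(A)$ is the final group topology with respect to countably many homomorphisms $\SL_2(\C)\to G(A)$, whose images generate $G(A)$. In the setting of \cite[Section~6]{GGH}, the same holds for the unitary form $K(A)$, with $\SU_2(\C)$ in place of $\SL_2(\C)$.

\begin{cor}
Let $\Gamma$ be a group generated by the images of countably many paths $p_k\colon[0,1]\to\Gamma$ starting at~$1$, and give $\Gamma$ the final group topology with respect to these paths. Then there is a continuous, open, surjective homomorphism $H\to\Gamma$. In particular, $G(A)$ and $K(A)$ are topological quotients of the Lie group~$H$.
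\end{cor}
\begin{proof}
Let $f\colon\R\to\Gamma$ be the curve which runs through $p_k$ and back on $[2k-2,2k]$, and which is constant with value~$1$ elsewhere. The homomorphism $\chi$ from Theorem~\ref{thmext} is surjective. The quotient topology it defines is a group topology which refines the given one and makes all $p_k$ continuous. Hence the two topologies agree.

For the last assertion, let $L$ be $\SL_2(\C)$ or $\SU_2(\C)$, and let $x_1,\ldots,x_d$ be a real basis of its Lie algebra. The paths $t\mapsto\exp(tx_j)$ generate~$L$. A homomorphism on~$L$ which is continuous along these paths is continuous, because $(t_j)\mapsto\prod_j\exp(t_jx_j)$ is a local homeomorphism at~$0$. So $G(A)$ and $K(A)$ satisfy the hypothesis.
\end{proof}

\begin{rem}
Our counterexamples to (Q2) and (Q3) are not metrizable, and we do not decide these two questions for Fr\'echet-Lie groups. Nor do we decide (Q1) for abelian groups. It would also be interesting to know whether Kac-Moody groups of indefinite type embed as closed subgroups in Lie groups modelled on~$\R^\infty$, as the polynomial loop groups do.
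\end{rem}

\end{document}
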